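\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\bs}{\bar s}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

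\title[Weak universality of the BO equation]{On the weak universality of the Benjamin--Ono equation with white noise data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Benjamin--Ono equation on the torus is a universal scaling limit at the regularity of white noise.
We consider Hamiltonian equations whose dispersion relation is strictly convex for positive frequencies and behaves like
$k|k|$ near zero, with a polynomial nonlinearity $u^2+O(u^3)$ and a smooth frequency cut-off. No integrability is assumed.
In an explicit frame whose speed diverges logarithmically, the rescaled solutions with white noise data converge almost surely,
at a polynomial rate and over polynomially long times. The limit does not depend on the model. It is a measure preserving flow,
and it is also the limit of smooth solutions of the Benjamin--Ono equation.
\end{abstract}

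\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Benjamin--Ono equation
\begin{equation}\label{eq:BO}
\partial_tu=\partial_x\big(|D|u-u^2\big),\qquad D:=-i\partial_x,
\end{equation}
for a real unknown $u(t,x)$ with $x\in\T:=\R/2\pi\Z$. It goes back to Benjamin \cite{Ben} and to Davis and Acrivos \cite{DA},
who obtained it as an approximation for long internal waves. The approximation retains two features of the medium: the dispersion
$k|k|$ at low frequency and the quadratic part of the nonlinearity. Everything else is discarded on the grounds that the wave is
smooth.

Equation \eqref{eq:BO} itself can be solved for data that are far from smooth. Using the Birkhoff coordinates of \cite{GK},
G\'erard, Kappeler and Topalov \cite{GKT} extended its flow $\mathcal S^t$ to $H^s(\T,\R)$ for $s>-1/2$ and showed that this
fails for $s=-1/2$. Another proof of well-posedness, valid also on the line, is due to Killip, Laurens and Vi\c san \cite{KLV}.
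G\'erard and Topalov \cite{GT} then reached the endpoint phase space $H^{-1/2,\sqrt{\log}}(\T,\R)$. Just outside this space lies
the real {\em white noise}
\[
\xi=\sum_{k\in\Z}\xi_ke^{ikx},\qquad \xi_{-k}=\overline{\xi_k},\qquad \E[\xi_k\xi_l]=\mathbf 1_{k+l=0},
\]
which is the Gaussian equilibrium state associated with the conserved quantity $\int u^2dx$. Invariant measures of higher
regularity were constructed in \cite{Deng,DTV,Tz}. Tzvetkov \cite{Tz} raised the problem of solving \eqref{eq:BO} with data $\xi$,
and found on the side of the Birkhoff coordinates that a logarithmically divergent translation should be needed.

These low regularity results rely on the exact integrability of \eqref{eq:BO}, which the systems that it approximates do not
share. It is therefore natural to ask whether solutions this rough still describe such systems. We show that they do, at the
level of white noise. Consider on the long circle $\R/2\pi N\Z$ the Hamiltonian equation
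\begin{equation}\label{eq:micro}
\partial_tU=i\omega_*(D)U-\partial_x\rho_*(D)F\big(\rho_*(D)U\big)
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(H1)] $\omega_*:\R\to\R$ is odd. On $[0,\infty)$ it is smooth, $\omega_*''>0$, and $\omega_*(y)=y^2+O(y^3)$ as $y\to0$.
\item[(H2)] $\rho_*:\R\to\R$ is smooth, even and supported in $[-1,1]$, with $\rho_*(0)=1$.
\item[(H3)] $F(U)=U^2+F_3U^3+F_4U^4+\cdots$ is a real polynomial.
\end{itemize}
Set $\omega(k):=N^2\omega_*(k/N)$ and $\rho(k):=\rho_*(k/N)$. In terms of $u_N(t,x):=NU(N^2t,Nx)$ we study the problem
\begin{equation}\label{eq:model}
\partial_tu_N=i\omega(D)u_N-N^2\partial_x\rho(D)F\big(N^{-1}\rho(D)u_N\big),\qquad u_N(0)=\xi .
\end{equation}
The modes $|k|>N$ rotate linearly. The other modes solve a divergence free system of ODEs which preserves their Euclidean norm.
Hence $u_N$ is global, and $u_N(t)$ is a white noise for every $t$. We observe it in the moving frame
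\begin{equation}\label{eq:V}
\widetilde u_N(t,x):=u_N(t,x+V_Nt),\qquad
V_N:=\sum_{l\ge1}\frac{4\rho(l)^4}{\omega'(l)}+\frac{3F_3}{N}\sum_{l\in\Z}\rho(l)^2=2\log N+O(1).
\end{equation}
Our main result is the following.

\begin{Th}\label{th:main}
There exist numbers $\e_n>0$, $n\in\Z$, and a random field $u_\infty(t)$, $t\in\R$, which is a measurable function of $\xi$ and
whose Fourier coefficients are almost surely continuous in $t$, such that for every $(\omega_*,\rho_*,F)$ satisfying
{\rm(H1)--(H3)} we have:
\begin{itemize}
\item[(i)] For every $n\in\Z$ and $A>0$,
\[
\PP\Big(\sup_{|t|\le N^{\e_n}}\big|\big\la\widetilde u_N(t)-u_\infty(t)\,\big|\,e^{inx}\big\ra\big|>N^{-\e_n}\Big)=O(N^{-A}).
\]
In particular, almost surely, every Fourier coefficient of $\widetilde u_N$ converges locally uniformly in time.
\item[(ii)] For $s<-1/2$ and $T>0$, $\ \sup_{|t|\le T}\E\,\|\widetilde u_N(t)-u_\infty(t)\|_{H^s}^2\to0$ as $N\to\infty$.
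\end{itemize}
\end{Th}

The limit solves \eqref{eq:BO} in the sense that it is a renormalized limit of smooth solutions. Let
$\xi^N:=\sum_{|k|\le N}\xi_ke^{ikx}$ and $H_N:=1+\sum_{l=1}^N1/l$.

\begin{Prop}\label{prop:BO}
Almost surely, every Fourier coefficient of $(\mathcal S^t\xi^N)(x+2H_Nt)$ converges in $\mathcal D'(\R_t)$ to the corresponding
coefficient of $u_\infty$.
\end{Prop}

\begin{Coro}\label{coro:flow}
The maps $\mathcal W^t:\xi\mapsto u_\infty(t)$ preserve the law of white noise, and for all $t,t'\in\R$ we have
$\mathcal W^{t+t'}=\mathcal W^t\circ\mathcal W^{t'}$ almost surely.
\end{Coro}

\begin{Rem}
Statements like Theorem \ref{th:main} are known as weak universality, after the case of the KPZ equation \cite{HQ}. For semilinear
wave equations see \cite{OT,GKO,STX,Liu}; the last of these papers lists the question as open for Schr\"odinger and KdV type
equations. The invariance of white noise for KdV was proved in \cite{QV,Oh,KMV}. The closest earlier work is the preprint of Deya
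\cite{Deya} on the defocusing cubic Schr\"odinger equation with white noise data. There one scheme, the Galerkin truncation, is
shown to converge by testing it against Birkhoff coordinates of the limit equation. Integrable structure is also combined with the
stationarity of a non-integrable flow in \cite{GMMP}.
\end{Rem}

\begin{Rem}
By the Cameron--Martin theorem, the almost sure convergence persists for data $\xi+u_0$ with $u_0\in L^2(\T,\R)$ deterministic.
The proof uses the smoothness of $\rho_*$, and we make no claim for a sharp cut-off. Nor do we prove uniqueness in a class of weak
solutions.
\end{Rem}

The difficulty is that a fixed proportion of the interacting modes have frequencies of order $N$, where \eqref{eq:model} is not
close to \eqref{eq:BO}. Moreover, the nonlinearity of \eqref{eq:BO} has infinite variance on white noise. We do not estimate
differences of solutions. Instead we insert a modification $v$ of $u_N$ into G\'erard's explicit formula \cite{G}, taken at a
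complex time. The error is then a matrix element of a Toeplitz operator between two vectors that solve equations involving the Lax
operator (Section \ref{sec:Lax}). These equations allow us to trade a derivative on the vectors for one more factor of $v$, which
gains $N^{1/2}$ (Section \ref{sec:forms}). The obstructions to this trade in degrees two, three and four are removed by the choice
of $v$, in the spirit of normal forms \cite{Sh} (Section \ref{sec:normal}). This step needs no integrability of the model:
resonances of at most four waves are trivial by convexity, and the obstructions vanish on them by time reversal symmetry. What is
left includes the five-wave interactions. It has size one up to logarithms, and it averages out in time (Section \ref{sec:conv}).

\medskip
\noindent{\em Notation.}
We write $\la f|g\ra:=\frac1{2\pi}\int_\T f\bar g\,dx$, $\la k\ra:=\max(1,|k|)$, and $\|\cdot\|_s$ for the norm of $H^s$. Let $\Pi$ be
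the projector onto the frequencies $k\ge0$ and $H^s_+:=\Pi H^s$. On these spaces we use the Toeplitz operators $T_gf:=\Pi(gf)$, the
shift $S:=T_{e^{ix}}$, and the Lax operator $L_v:=D-T_v$. The notation $X\lesssim Y$ means $X\le C(\log N)^CY$, so that
{\em powers of $\log N$ are ignored}. Here $C$ may depend on the model and on the index $n$ of the Fourier coefficient under study.
Exponents denoted by $C_n$ depend only on $n$. An event has {\em overwhelming probability} if its complement has probability
$O(N^{-A})$ for all $A$. We use Wick's formula and Gaussian hypercontractivity freely \cite{Janson}. Finally, $\chi$ is a smooth
even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\section{The Lax operator and complex times}\label{sec:Lax}
In this section we study how the explicit formula varies along an approximate solution of \eqref{eq:BO}. Fix $n\ge1$. For smooth
real $v$ and $\im\tau\ge0$ put
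\begin{equation}\label{eq:Phi}
\Phi(\tau,v):=\big\la\big(e^{i\tau(2L_v+1)}S^*\big)^n\,\Pi v\,\big|\,1\big\ra .
\end{equation}
G\'erard's formula \cite[Theorem 3 and Remark 1]{G} states that for real $t$, $\Phi(t,v)$ is the $n$-th Fourier coefficient of
$\mathcal S^tv$. Since $L_v$ is bounded below, $\Phi$ is holomorphic in $\im\tau>0$ and continuous up to the real axis. Hence the
identities
\begin{equation}\label{eq:sym}
\begin{gathered}
\Phi(\tau,\mathcal S^tv)=\Phi(\tau+t,v),\qquad \Phi(\tau,v(\cdot+y))=e^{iny}\Phi(\tau,v),\\
\Phi(\tau,v-y)=e^{2iny\tau}\Phi(\tau,v),\qquad t,y\in\R,
\end{gathered}
\end{equation}
extend from real to complex $\tau$. Suppose that $v(t)$ is a $C^1$ curve of smooth real functions such that
\begin{equation}\label{eq:defect}
\partial_tv=\partial_x\big(|D|v-v^2\big)+\gamma\,\partial_xv+e
\end{equation}
for some constant $\gamma\in\R$. We call $e$ the {\em defect}. For $\im\tau>0$, \eqref{eq:sym} gives
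\begin{equation}\label{eq:Duhamel}
\frac{d}{dt}\Big(e^{-in\gamma t}\,\Phi(\tau-t,v(t))\Big)=e^{-in\gamma t}\,d_v\Phi(\tau-t,v(t))\,[e(t)] .
\end{equation}

We now compute the differential. Let $\kappa\ge2$ and $D_\kappa:=D+\kappa$. A real trigonometric polynomial $v$ is called
{\em admissible} if
\[
\|\Pi v\|_{-1/2}\le\kappa\qquad\text{and}\qquad\big\|D_\kappa^{-1/2}T_vD_\kappa^{-1/2}\big\|_{L^2\to L^2}\le1/2 .
\]
In this case $\frac12D_\kappa\le L_v+\kappa\le\frac32D_\kappa$. Let $\Gamma$ be the clockwise oriented boundary of the half-strip
$\{\re z\ge-\kappa,\ |\im z|\le1/\kappa\}$. By the spectral theorem, $R(z):=(L_v-z)^{-1}$ satisfies
\begin{equation}\label{eq:res}
\|R(z)\|_{H^{-1/2}_+\to H^{1/2}_+}\le C\kappa(\kappa+|z|),\qquad z\in\Gamma .
\end{equation}
For $\im\tau>0$, Cauchy's formula yields
\begin{equation}\label{eq:contour}
\Phi(\tau,v)=\int_{\Gamma^n}G(z,v)\prod_{j=1}^n\frac{e^{i\tau(2z_j+1)}\,dz_j}{2\pi i},\qquad
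G(z,v):=\big\la R(z_n)S^*\cdots R(z_1)S^*\Pi v\,\big|\,1\big\ra .
\end{equation}
Put $Z:=\kappa+\max_j|z_j|$. If $\im\tau=1/\kappa$ and $|\re\tau|\le\kappa$, then
$|e^{i\tau(2z_j+1)}|\le Ce^{-2\re z_j/\kappa}$ on $\Gamma$. For such $\tau$, a bound $Z^{C_n}$ on $G$ or on its variations
therefore becomes a bound $C\kappa^{C_n}$ after integration, with a larger $C_n$.

Set $g_j:=R(z_j)S^*\cdots R(z_1)S^*\Pi v$ and $g_j':=R(\bar z_j)S\cdots SR(\bar z_n)1$. Define $f=(f_1,\dots,f_n)$ and
$f'=(f_1',\dots,f_n')$ by
\[
f_1:=1+Sg_1,\qquad f_j:=Sg_j\quad(j\ge2),\qquad f_j':=Sg_j'\quad(j\ge1).
\]
Let $\Psi(x):=\Psi_0+\Psi_{-1}e^{-ix}$, where $\Psi_0$ is the diagonal matrix with entries $z_j+1$ and
$\Psi_{-1}(y_1,\dots,y_n):=(0,y_1,\dots,y_{n-1})$. Finally let $\widetilde\omega(a):=\omega(\min(a,N))$ for $a\ge0$, and
$\DD:=\partial_t-i\widetilde\omega(D)$.

\begin{Lem}\label{lem:vectors}
Let $v$ be admissible and $z\in\Gamma^n$. Then $d_vG(z,v)[e]=\la T_ef|f'\ra$, $\ \|f\|_{1/2}+\|f'\|_{1/2}\le Z^{C_n}$, and
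\begin{equation}\label{eq:Lax}
Df=T_{v+\Psi}f\quad\text{and}\quad Df'=T_{v+\Psi}^*f'\qquad\text{at all frequencies}\ge2 .
\end{equation}
Along a $C^1$ curve of admissible potentials, with $\mathcal K:=T_{\partial_tv}-i[\widetilde\omega(D),T_v]$,
\begin{equation}\label{eq:Df}
\|\DD f\|_{1/2}+\|\DD f'\|_{1/2}\le CZ^{C_n}\big(N+\|\mathcal K\|_{H^{1/2}_+\to H^{-1/2}_+}\big).
\end{equation}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:vectors}]
The resolvent identity gives $d_vG[e]=\sum_j\la T_eg_j|g_j'\ra+\la S^*\Pi e|g_1'\ra$. This equals $\la T_ef|f'\ra$ because
$S^*T_eS=T_e$. The bound on $f,f'$ follows from \eqref{eq:res}. We have $(L_v-z_1)g_1=S^*\Pi v$ and $(L_v-z_j)g_j=S^*g_{j-1}$ for
$j\ge2$. These equations say that $(D-T_{v+\Psi})f=0$ at all frequencies $\ge1$. In the same way,
$(D-T^*_{v+\Psi})f'=(0,\dots,0,e^{ix})$ at those frequencies. This proves \eqref{eq:Lax}.

Applying $\DD$ to the equation for $f$ we find, at frequencies $\ge1$,
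\[
(D-T_{v+\Psi})\DD f=\mathcal Kf-i\Psi_{-1}[\widetilde\omega(D),S^*]f .
\]
The last commutator has norm $O(N)$, and $\DD f$ has zero mean. Hence this is a triangular system for the functions $S^*\DD f_j$
with diagonal operators $L_v-z_j$, and \eqref{eq:res} gives the bound for $\DD f$. The argument for $f'$ is the same, with the
additional bounded source $-i\omega(1)e^{ix}$.
\end{proof}

\section{Multilinear forms modulo the Lax operator}\label{sec:forms}
In this section we set up a calculus which exploits \eqref{eq:Lax}. Here and in Section \ref{sec:normal},
$u=\sum u_le^{ilx}$ is a white noise. For $k=(k_1,\dots,k_j)$ we write $\wick{u_k}:=\wick{u_{k_1}\cdots u_{k_j}}$ for the Wick
product, and
\[
m:=\sum k_i,\quad M:=\max|k_i|,\quad\mu:=\min|k_i|,\quad\Omega:=\sum\omega(k_i),\quad\Delta:=\Omega-m|m| .
\]
For $j=4$, $\nu$ denotes the smallest of the numbers $|k_i|+|k_{i'}|$ and $|k_i+k_{i'}|+|k_i+k_{i''}|$, the indices being
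distinct. All symbols below are real, symmetric in $k$, and supported in $M\le2N$. Symmetrization is denoted by $\Sym$.

\subsection*{The modified field}
We will take
\begin{equation}\label{eq:v}
v=w+q,\qquad w:=\sigma(D)u,\qquad q=q_3+q_4,\qquad\sigma(l):=\rho(l)\sqrt{2|l|/\omega'(|l|)} .
\end{equation}
Note that $\sigma$ is a smooth function of $|l|/N$ with $\sigma(0)=1$. The functions $q_j=\sum_{k\in\Z^j}q_j(k)\wick{u_k}e^{imx}$
will be chosen in Section \ref{sec:normal}. For now we only assume that their symbols are even and satisfy
\begin{equation}\label{eq:Q}
|q_3(k)|\lesssim\frac{\mathbf 1_{|m|\le\mu}}{N\la M\ra},\qquad
|q_4(k)|\lesssim\frac{\mathbf 1_{|m|\le\nu}}{N\la M\ra\la\nu\ra}.
\end{equation}
Norms in $\ell^2$ are always taken on a hyperplane $m=\mathrm{const}$. On such a hyperplane $\sum_{M\le R}\la\nu\ra^{-2}\lesssim R$
for $1\le R\le2N$. A dyadic summation in $M$ gives
\begin{equation}\label{eq:Qnorms}
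\begin{gathered}
\|q_3\|_{\ell^2}\lesssim N^{-1},\qquad\|Mq_3\|_{\ell^2}\lesssim1,\qquad\|q_4\|_{\ell^2}\lesssim N^{-1}\la m\ra^{-1/2},\\
\|M^{1/2}q_4\|_{\ell^2}\lesssim N^{-1},\qquad\|Mq_4\|_{\ell^2}\lesssim N^{-1/2}.
\end{gathered}
\end{equation}

\subsection*{Small and fast forms}
The {\em form} of degree $j\ge0$ with symbol $r$ is the matrix, acting on Fourier coefficients,
\[
\Op(r)_{ba}:=\sum_{k\in\Z^j,\ m=b-a}r(k;a,b)\wick{u_k},\qquad a,b\ge0 .
\]
We also allow $r$ to depend on at most three further variables $p_1,p_2,\dots$. They are summed over $\{0,-1\}$ with the matrix
factor $\Psi_{p_1}\Psi_{p_2}\cdots$, and the constraint becomes $b-a=m+\sum p_i$. Such a form is a finite sum of scalar forms,
independent of $z$, multiplied by constant matrices of norm $O(Z^3)$. The notions below refer to these scalar forms.

In Sections \ref{sec:forms}--\ref{sec:conv} we put
\[
s:=a+b,\qquad\bs:=\min(\la s\ra,N).
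\]
Whenever derivatives of $r$ are mentioned, $r$ is a Lipschitz function on the convex set of real $(k,p,a,b)$ with $a,b\ge0$ and
$|p_i|\le1$ which satisfy the constraint. Second derivatives are taken within the regions where the $k_i$ have fixed signs. We call
$r$ {\em odd} if $r(-k;b,a)=-r(k;a,b)$ when $p=0$. An odd symbol of degree zero vanishes when $p=0$. More generally,
\begin{equation}\label{eq:odd}
r(k;0,0)=0\quad\text{if $r$ is odd, $p=0$, and $-k$ is a permutation of $k$.}
\end{equation}

All matrices $\A$ below vanish for $|b-a|>CN$, and their entries are polynomials in $u$ of bounded degree. We have
\[
|\la\A f|f'\ra|\le\|\A\|_\#\|f\|_{1/2}\|f'\|_{1/2},\qquad\|\A\|_\#^2:=\sum_{a,b}\frac{|\A_{ba}|^2}{\la a\ra\la b\ra}.
\]
The {\em size} of $\A$ is $\sup_{a,b}\|\A_{ba}\|_{L^2(\PP)}$. Since $\sum_{|b-a|\le CN}\la a\ra^{-1}\la b\ra^{-1}\lesssim1$, the size
controls $(\E\|\A\|_\#^2)^{1/2}$. The size of $\Op(r)$ is at most $C\sup_{a,b}\|r\|_{\ell^2}$. We call $\A$ {\em small} if
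$\E\|\A\|_\#^2\lesssim N^{-1}$. This is the case if $\A$ has size $\lesssim N^{-1/2}$. It is also the case if $\A=\Op(r)$ has degree
zero and $|r|\lesssim\bs/N$, because then $|b-a|\le3$. By H\"older's inequality, hypercontractivity and \eqref{eq:Qnorms},
\begin{equation}\label{eq:Holder}
\text{size}(\A T_q)\lesssim\text{size}(\A),\qquad\text{size}(\A T_{q_4})\lesssim N^{-1/2}\,\text{size}(\A),
\end{equation}
and likewise for the products in the opposite order.

We call $\Op(r)$ {\em fast} if, uniformly in $a,b$ and $E\in\R$,
\[
\|r\|_{\ell^2}\lesssim1\qquad\text{and}\qquad\big\|r\,\mathbf 1_{|\Omega-E|\le N^{7/4}}\big\|_{\ell^2}\lesssim N^{-1/16}.
\]
It suffices to check these bounds for each term of a majorant of $|r|$.

\begin{Lem}\label{lem:fast}
Let $j\ge3$. The two bounds above hold for $N^{-1}W(k_3,\dots,k_j)\mathbf 1_{M\le2N}$ provided that $\sum W^2\lesssim1$ on each set
$\{k_3+\dots+k_j=\mathrm{const},\ |k_i|\le2N\}$. In particular, $\Op(r)$ is fast if $|r|\lesssim N^{-(j-1)/2}$.
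\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:fast}]
Sum first over $k_3,\dots,k_j$ with $\ell=k_1+k_2$ fixed. There are $O(N)$ values of $\ell$, and $O(N)$ choices of $k_1$ for each
$(k_3,\dots,k_j)$. By Lemma \ref{lem:resonance} (iii), only $O(N^{7/8}+N^{7/4}/\la\ell\ra)$ of these choices satisfy
$|\Omega-E|\le N^{7/4}$. The two squared norms are thus $\lesssim1$ and $\lesssim N^{-2}N^{15/8}$.
\end{proof}

We will also meet {\em mixed forms} of degree $j$, with entries
\[
\sum_{m+\ell=b-a}y(k,\ell;a,b)\wick{u_k}\widehat q(\ell),\qquad k\in\Z^j .
\]
Here $y$ is called odd if $y(-k,-\ell;b,a)=-y(k,\ell;a,b)$.

\begin{Lem}\label{lem:mixed}
Consider a mixed form of degree $j$.
\begin{itemize}
\item[(i)] If $j=1$ and $|y|\lesssim1$, it has size $\lesssim N^{-1/2}$.
\item[(ii)] If $j=2$, $y$ is odd and $|y|\lesssim1$, it is a sum of small and fast forms and of a form of degree one with an odd
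symbol $\lesssim\bs/N$.
\item[(iii)] If $j=3$, $y$ is odd and $|y|\lesssim N^{-1}$, it is small.
\end{itemize}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:mixed}]
We expand by Wick's formula. By \eqref{eq:Q}, the sum of $|q_3|$ over one variable is $\lesssim N^{-1}$. Its sum over two variables
is $\lesssim\la k'\ra/N$, where $k'$ is the remaining variable. The sum of $|q_4|$ over one variable is
$\lesssim N^{-1}\la M'\ra^{-1}$, where $M'$ is the largest modulus of the remaining variables, because $\la\nu\ra\ge\la m\ra$. Its sum
over two variables is $\lesssim N^{-1}$.

(i) The term without contraction has size $\lesssim(\sum_\ell N^{-2})^{1/2}\lesssim N^{-1/2}$. The contracted terms have degrees
$2$ and $3$, with symbols $\lesssim N^{-1}$ and $\lesssim N^{-1}\la M'\ra^{-1}$.

(ii) With $q_3$, the terms with zero, one and two contractions have degrees $5$, $3$ and $1$. The first is fast by Lemma
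\ref{lem:fast} with $W=N|q_3|$. The second has a symbol $\lesssim N^{-1}$ and is fast. The third has an odd symbol
$\lesssim\la m\ra/N\lesssim\bs/N$. With $q_4$, the term without contraction has size
$\lesssim(N\sum_\ell N^{-2}\la\ell\ra^{-1})^{1/2}$. The other two have degrees $4$ and $2$, with symbols
$\lesssim N^{-1}\la M'\ra^{-1}$ and $\lesssim N^{-1}$. These three sizes are $\lesssim N^{-1/2}$.

(iii) The part with $q_4$ is small by H\"older's inequality, as in \eqref{eq:Holder}. With $q_3$, the term without contraction has
size $\lesssim(\sum_\ell N^{-2})^{1/2}$. The next two have degrees $4$ and $2$, with symbols $\lesssim N^{-2}$ and
$\lesssim N^{-1}$, so they are small. The last has degree zero and is odd, so it vanishes.
\end{proof}

\subsection*{Reduction}
We write $\A\equiv\A'$ if $\la\A f|f'\ra=\la\A'f|f'\ra$ for all smooth $f,f'$ satisfying \eqref{eq:Lax}. We say that $\A$ is
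{\em negligible} if it is equivalent in this sense to a sum of a bounded number of small and fast forms.

Choose smooth functions $\theta_0,\theta_1$ such that $\theta_0=0$ on $(-\infty,\frac13]$, $\theta_0(y)+\theta_0(1-y)=1$,
$\theta_1=0$ on $(-\infty,3]$ and $\theta_1=1$ on $[4,\infty)$. Let $\theta(a,b):=\theta_0(a/s)\theta_1(s)$. Thus $\theta=0$ if
$a\le\max(1,b/2)$, and $\theta=1$ if $a\ge\max(4,2b)$. To a symbol $r$ we associate
\[
c^+:=\frac{\theta(a,b)}{a}\,r,\qquad c^-:=\frac{\theta(b,a)}{b}\,r,\qquad r^\flat:=(1-\theta_1(s))\,r,
\]
extending $c^+$ by zero to $a<0$ and $c^-$ by zero to $b<0$. We write $c$ for the pair $c^\pm$, and
$c\star g:=\Op(c^+)T_g+T_g\Op(c^-)$. Since $\Op(r)=\Op(r^\flat)+\Op(c^+)D+D\Op(c^-)$, \eqref{eq:Lax} gives
$\Op(r)\equiv\Op(r^\flat)+c\star(w+q+\Psi)$. Expanding $c\star w$ by Wick's formula, we obtain the {\em reduction} of $r$:
\begin{equation}\label{eq:reduce}
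\Op(r)\equiv\Op(r^\uparrow)+\Op(r^\downarrow)+c\star q+c\star\Psi+\Op(r^\flat).
\end{equation}
If $r$ has degree $j$, then $r^\uparrow$ and $r^\downarrow$ have degrees $j+1$ and $j-1$, and
\begin{align*}
r^\uparrow(k,l;a,b)&=\Sym\ \sigma(l)\big[c^+(k;a+l,b)+c^-(k;a,b-l)\big],\\
r^\downarrow(k';a,b)&=j\sum_{l\in\Z}\sigma(l)\big[c^+(k',-l;a+l,b)+c^-(k',l;a,b+l)\big].
\end{align*}
The form $c\star\Psi$ has one more variable $p$, and its symbol is $c^+(k;a+p,b)+c^-(k;a,b-p)$. All the terms in
\eqref{eq:reduce} are odd if $r$ is odd.

For $\alpha\in\{1,2,3\}$ we say that $r$ has {\em order} $\alpha$ if $|\nabla^hr|\lesssim\bs^{\,\alpha-h}/N$ for
$0\le h\le\min(\alpha,2)$. In that case, for the same values of $h$,
\begin{equation}\label{eq:orders}
|\nabla^hc^\pm|\lesssim\frac{\bs^{\,\alpha-1-h}}N,\qquad|\nabla^hr^\downarrow|\lesssim N^{\alpha-1-h},\qquad
|\nabla^hr^\uparrow|\lesssim N^{\alpha-2-h}\ \text{ if }h<\alpha .
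\end{equation}
For $h=\alpha$ the second bound uses $\sum_{|l|\le N}(\la s+l\ra^{-1}+N^{-1})\lesssim1$.

\begin{Lem}\label{lem:low}
A form with an odd symbol $r$ of degree $j$ is negligible in each of the following cases:
\begin{itemize}
\item[(a)] $j\le2$, $|r|\lesssim1$ and $|\nabla r|\lesssim N^{-1}$;
\item[(b)] $j=1$, there are no variables $p$, and $|r|\lesssim\bs/N$;
\item[(c)] $j=1$, there are no variables $p$, and $r$ has order $2$.
\end{itemize}
If variables $p$ are present in {\rm(c)}, then $\Op(r)-\Op(r^\downarrow)$ is negligible.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:low}]
(a) By \eqref{eq:odd}, $r$ vanishes wherever $s=0$ and $p=0$. Every point lies within $O(\la s\ra)$ of this set, so $r$ has order
$1$. If $j=0$ the form is therefore small. If $j\in\{1,2\}$ we reduce. As $|c^\pm|+|r^\flat|\lesssim N^{-1}$, the last three terms of
\eqref{eq:reduce} are small, by \eqref{eq:Holder}. As $|r^\uparrow|\lesssim N^{-1}$, the first term is small if $j=1$ and fast if
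$j=2$. By \eqref{eq:orders}, $r^\downarrow$ satisfies (a) in degree $j-1$, and we conclude by induction.

(b) The same argument applies, and now $r^\downarrow=0$ by oddness.

(c) By \eqref{eq:orders}, $\Op(r^\uparrow)$ and $c\star\Psi$ satisfy (a). The form $\Op(r^\flat)$ is small, and so is $c\star q$ by
Lemma \ref{lem:mixed} (i). Only $\Op(r^\downarrow)$ remains. It vanishes if there are no variables $p$.
\end{proof}

\section{The normal form}\label{sec:normal}
In this section we choose $q_3$, $q_4$ and $\gamma$. The variance of $\rho(D)u$ is $\sum\rho(l)^2=O(N)$. Expanding $F$ in the
corresponding Hermite polynomials, we write \eqref{eq:model} as
\begin{equation}\label{eq:Wickmodel}
\partial_tu=i\omega(D)u-A_1\partial_x\rho(D)^2u-\sum_{d\ge2}A_dN^{2-d}\,\partial_x\rho(D)\wick{(\rho(D)u)^d},
\end{equation}
where $A_1=3F_3N^{-1}\sum\rho(l)^2+O(N^{-1})$, $A_2=1+O(N^{-1})$ and $A_d=O(1)$. Let
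$\LL=\LL_0+\LL_1+\sum_{d\ge2}\LL_d$ be the corresponding decomposition of the derivative along the flow. The operator $\LL_0$
multiplies symbols by $i\Omega$. The others are described in Lemma \ref{lem:generator}.

\begin{Prop}\label{prop:normal}
There exist even symbols $q_3,q_4$ satisfying \eqref{eq:Q} and a real constant $\gamma$ with
\begin{equation}\label{eq:gamma}
\Big|\gamma+V_N-2-2\sum_{l\ge1}\frac{\sigma(l)^2}{l}\Big|\lesssim N^{-1}
\end{equation}
such that, for $v$ as in \eqref{eq:v} and $e:=\LL v-\partial_x(|D|v-v^2)-\gamma\partial_xv$, the matrix $T_e$ is negligible.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
Put $\delta(l):=\omega(l)-l|l|$, $r_1:=\delta(m)\sigma(m)$, and
\[
\Lambda_d:=-N^{2-d}\,m\,(\sigma\rho)(m)\prod_{i=1}^d\rho(k_i),\qquad
B(k_1,k_2):=\sigma(k_1)\sigma(k_2)-(\sigma\rho)(m)\rho(k_1)\rho(k_2).
\]
Write $\gamma=\beta-A_1$, where $\beta$ is to be chosen. By \eqref{eq:Wickmodel},
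\begin{equation}\label{eq:list}
\begin{aligned}
-iT_e={}&\Op(r_1)+\Op(mB)+\Op\big(m\sigma(m)[A_1(1-\rho(m)^2)-\beta]\big)\\
&+(A_2-1)\Op(\Lambda_2)+\sum_{d\ge3}A_d\Op(\Lambda_d)+\Op(\Delta q_3)+\Op(\Delta q_4)\\
&-iT_{(\LL-\LL_0)q}+2T_{D(wq)}+T_{D(q^2)}-\gamma T_{Dq}.
\end{aligned}
\end{equation}
We will reduce in turn four odd symbols $r_j$ of degrees $j=1,\dots,4$, with associated pairs $c_j$. The definitions of $\beta$ and
$q_3$ will not involve $q$, and that of $q_4$ will only involve $q_3$. We may therefore use \eqref{eq:Q} throughout. For a symbol
$r$ we write $r^0(k):=r(k;\max(-m,0),\max(m,0))$.

\medskip
(1) {\em Degree one.} By (H1), $r_1$ has order $3$. In its reduction, $r_1^\downarrow=0$ and $\Op(r_1^\flat)$ is small. We keep
$r_1^\uparrow$ for Step (2) and $c_1\star q$ for Step (5).

The symbol $r_\Psi$ of $c_1\star\Psi$ has order $2$. By Lemma \ref{lem:low}, we only have to consider the symbol
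$r_\Psi^\downarrow(p;a,b)$ of degree zero. It vanishes for $p=0$. By \eqref{eq:orders}, its restriction to $p=-1$ is therefore
$\lesssim1$ and has Lipschitz constant $\lesssim N^{-1}$ in $a$. At $(a,b)=(1,0)$, the term with index $l$ in the sum defining it is
\[
\sigma(l)\,\frac{r_1(-l)+r_1(l)}{(a+l)(b+l)}=0\qquad\text{if }l\ge C .
\]
It is $\lesssim N^{-1}$ if $0\le l<C$, and it is zero if $l<0$. Hence $|r_\Psi^\downarrow|\lesssim\bs/N$, and $c_1\star\Psi$ is
negligible.

\medskip
(2) {\em Degree two.} We claim that $r_2:=r_1^\uparrow+mB$ has order $2$. Both terms satisfy $|\nabla^h\cdot|\lesssim N^{1-h}$ for
$h\le2$. So we only need to consider $h\le1$ and $s\le N$. If $M\le20\la s\ra$, each term satisfies the required bounds, by the
first estimate in \eqref{eq:orders} and because $B(0,0)=0$ and $|\nabla B|\lesssim N^{-1}$. If $M>20\la s\ra$, we may assume that
$k_1>0>k_2$. Since $a+k_1=b-k_2$, we then have
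\[
r_1^\uparrow=\sigma(k_1)\sigma(k_2)\,\frac{\delta(k_1)+\delta(k_2)}{2(a+k_1)} .
\]
Thus $r_2=mg$, where
\[
g:=B+\frac{\sigma(k_1)\sigma(k_2)}{2(a+k_1)}\int_0^1\delta'(k_1-ym)\,dy .
\]
As $|\delta'(l)|\le Cl^2/N$ and $|\delta''(l)|\le C|l|/N$, we have $|\nabla g|\lesssim N^{-1}$ in this region. At $s=0$,
\[
g=\sigma(k_1)^2\,\frac{\omega'(k_1)}{2k_1}-\rho(k_1)^2=0
\]
by the choice of $\sigma$. Hence $|g|\lesssim s/N$. Since $|m|\le s$, the claim follows.

In the reduction of $r_2$, the form $\Op(r_2^\flat)$ is small and $c_2\star\Psi$ satisfies Lemma \ref{lem:low} (a). The form
$c_2\star q$ is negligible by Lemma \ref{lem:mixed} (ii) and Lemma \ref{lem:low} (b). We keep $r_2^\downarrow$ and $r_2^\uparrow$ for
the next two steps.

\medskip
(3) {\em The speed of the frame.} The symbol $r_2^\downarrow$ is an antisymmetric function of $(a,b)$. By \eqref{eq:orders}, its
second derivatives are $\lesssim N^{-1}$ in each of the sectors $a\le b$ and $a\ge b$. It vanishes on the diagonal, so its
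linearization at the origin in the first sector is $\beta'(b-a)$ for some $|\beta'|\lesssim1$. By antisymmetry, the linearization in
the second sector is the same. We choose $\beta:=r_2^\downarrow(1;0,1)$, so that $|\beta-\beta'|\lesssim N^{-1}$. The sum of
$r_2^\downarrow$ and the third symbol in \eqref{eq:list} then has order $2$. It is negligible by Lemma \ref{lem:low} (c).

Let us compute $\beta$. In this paragraph $\approx$ denotes equality up to an error $\lesssim N^{-1}$. The terms with $l\le C$
contribute only to the error, so
\[
\beta\approx2\sum_{l\ge1}\sigma(l)\Big[\frac{r_2(1,-l;l,1)}{l}+\frac{r_2(1,l;0,l+1)}{l+1}\Big].
\]
We have $r_1^\uparrow(1,-l;l,1)\approx-\frac{\sigma(1)r_1(l)}{2(l+1)}$ and $r_1^\uparrow(1,l;0,l+1)\approx\frac{\sigma(1)r_1(l)}{2l}$.
These two contributions cancel, and
\[
\beta\approx2\sum_{l\ge1}\sigma(l)\big[B(1,l)-B(1,-l)\big]+2\sum_{l\ge1}\frac{\sigma(l)B(1,-l)}{l}.
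\]
The general term of the first sum is $\rho(1)(\sigma\rho)(l)\,[(\sigma\rho)(l-1)-(\sigma\rho)(l+1)]$, so this sum telescopes to
$\rho(1)^2\sigma(1)\approx1$. Moreover $B(1,-l)\approx\sigma(l)(1-\rho(l)^2)$. Therefore
\[
\beta\approx2+2\sum_{l\ge1}\frac{\sigma(l)^2}l-\sum_{l\ge1}\frac{4\rho(l)^4}{\omega'(l)},
\]
which proves \eqref{eq:gamma}.

\medskip
(4) {\em Degree three.} The odd symbol $\widetilde r_3:=r_2^\uparrow+A_3\Lambda_3$ satisfies $|\widetilde r_3|\lesssim1$ and
$|\nabla\widetilde r_3|\lesssim N^{-1}$. By \eqref{eq:odd} it vanishes at the points $(l,-l,0;0,0)$. Hence
$|\widetilde r_3^{\,0}|\lesssim(\mu+|m|)/N$. With $\e_0$ as in Lemma \ref{lem:resonance}, define for $k\in\R^3$
\[
q_3:=-\zeta\,\frac{\widetilde r_3^{\,0}}{\Delta},\qquad\zeta:=\min(1,\mu^2)\,\chi\Big(\frac{2m}{\e_0\mu}\Big),
\]
and put $q_3=\zeta=0$ if $\mu=0$. This symbol is even. Where $\zeta\ne0$ we have $|\Delta|\ge M\mu/C$ by Lemma
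\ref{lem:resonance} (i), and $|\nabla\Delta|\le CM$. Also $|\nabla\zeta|\le C\min(1,\mu^2)/\mu$. It follows that $q_3$ satisfies
\eqref{eq:Q}, and that
\begin{equation}\label{eq:gradq}
|\nabla q_3|\lesssim\frac{\mathbf 1_{|m|\le\mu}}{N\la M\ra\la\mu\ra}.
\end{equation}
The symbol $r_3:=\widetilde r_3+\Delta q_3=\widetilde r_3-\zeta\widetilde r_3^{\,0}$ satisfies $|r_3|\lesssim1$ and
$|\nabla r_3|\lesssim N^{-1}$. At $s=0$ it equals $(1-\min(1,\mu^2))\widetilde r_3^{\,0}$, which is $\lesssim N^{-1}$. So $r_3$ has
order $1$.

In its reduction, $\Op(r_3^\flat)$ and $c_3\star\Psi$ are fast, $c_3\star q$ is small by Lemma \ref{lem:mixed} (iii), and
$r_3^\downarrow$ satisfies Lemma \ref{lem:low} (a). We keep $r_3^\uparrow$ for Step (7).

\medskip
(5) {\em The terms bilinear in $w$ and $q$.} The sum $2T_{D(wq)}+c_1\star q$ is a mixed form of degree one with the odd symbol
\[
y(k,\ell;a,b)=2(b-a)\sigma(k)+c_1^+(k;a+\ell,b)+c_1^-(k;a,b-\ell).
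\]
In the relevant range $|\ell|\le CN$ we have $|y|\lesssim N$ and $|\nabla y|\lesssim1$. The odd function
$y_0(\ell):=y(-\ell,\ell;0,0)$ is supported in $|\ell|\le N$, and it satisfies $|y_0|\lesssim\ell^2/N$ and $|y_0'|\lesssim|\ell|/N$.
We split $y=y_0(\ell)\chi(k/N)+y_1$.

Consider the first part. With $q_4$ it gives a symbol $\lesssim N^{-2}$ of degree five and its contraction, which is
$\lesssim N^{-1}$ of degree three. Both are fast. With $q_3$ it gives the symbol
\[
r_*:=\Sym\ y_0(k_1+k_2+k_3)\,\chi(k_4/N)\,q_3(k_1,k_2,k_3)
\]
and a contraction. By \eqref{eq:Q} and \eqref{eq:gradq}, the expression being symmetrized is $\lesssim N^{-1}$ and has gradient
$\lesssim N^{-2}$. Hence the contraction satisfies Lemma \ref{lem:low} (a). We keep $r_*$ for Step (7).

The symbol $y_1$ vanishes at $s=0$, so $|y_1|\lesssim\bs$ and $|\nabla y_1|\lesssim1$. We reduce it as in \eqref{eq:reduce}, treating
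$\widehat q(\ell)$ as a coefficient. The associated mixed symbols satisfy $|c^\pm|\lesssim1$ and $|\nabla c^\pm|\lesssim1/\bs$. By
Lemma \ref{lem:mixed} (i) and \eqref{eq:Holder}, the last three terms of the reduction are small. The mixed form with symbol
$y_1^\uparrow$ is negligible by Lemma \ref{lem:mixed} (ii) and Lemma \ref{lem:low} (b). The odd symbol $y_1^\downarrow(\ell;a,b)$
has gradient $\lesssim1$ and vanishes for $\ell=0$. Thus $|y_1^\downarrow|\lesssim|\ell|$. With $q_3$ it gives a symbol
$\lesssim N^{-1}$ of degree three, which is fast. With $q_4$ it gives a small form, by \eqref{eq:Qnorms}.

\medskip
(6) {\em The other terms of \eqref{eq:list}.} The form $(A_2-1)\Op(\Lambda_2)$ satisfies Lemma \ref{lem:low} (a), and
$\Op(\Lambda_d)$ is fast for $d\ge5$. The term $\gamma T_{Dq}$ is handled like $y_1^\downarrow$. In
$D(q^2)=2q\,Dq_3+2q\,Dq_4$, the first term is covered by Lemma \ref{lem:mixed} (iii). The second has size
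$\lesssim\sum_{|\ell|\le CN}N^{-2}\la\ell\ra^{1/2}\lesssim N^{-1/2}$.

We turn to $(\LL-\LL_0)q$. By Lemma \ref{lem:generator} and \eqref{eq:Qnorms}, $\LL_dq_4$ for $d\ne0,2$ and $\LL_dq_3$ for $d\ge4$
give small forms. The symbol of $\LL_1q_3$ is $\lesssim N^{-1}$, hence fast. By \eqref{eq:Ld} and the bound $M|q_3|\lesssim N^{-1}$,
the components of $\LL_3q_3$ of degrees five and three have symbols $\lesssim N^{-2}$ and $\lesssim N^{-1}$. They are fast. The
component of degree one is a bounded multiple of
\[
\frac{\rho(m)}N\sum_{k_1+k_2+k_3=m}k_3\,\rho(k_1)\rho(k_2)\rho(k_3)\,q_3(k).
\]
By symmetry we may replace $k_3$ by $m/3$. So this odd symbol is $\lesssim|m|/N$, and Lemma \ref{lem:low} (b) applies.

It remains to consider $\LL_2q_j$, which consists of the symbols $q_j^{\rm s}$ and $q_j^{\rm m}$ of Lemma \ref{lem:generator}. We
keep $q_3^{\rm s}$ for Step (7). Up to a constant and symmetrization,
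\[
q_3^{\rm m}(k_1,k_2)=k_1\rho(k_1)\sum_l\rho(l)\rho(k_1-l)\,q_3(l,k_1-l,k_2).
\]
Let $M,\mu$ refer to the argument of $q_3$. We always have $|k_1|\le2M$, and $|k_1|\le2\mu$ on the support of $q_3$ if
$\mu=|k_2|$. Hence $|k_1|\la M\ra^{-1}\la\mu\ra^{-1}\le2\la l\ra^{-1}+2\la k_1-l\ra^{-1}$. By \eqref{eq:Q} and \eqref{eq:gradq},
$q_3^{\rm m}$ satisfies Lemma \ref{lem:low} (a).

The symbol $q_4^{\rm s}$ is majorized by permutations of $C|k_4+k_5|\,|q_4(k_1,k_2,k_3,k_4+k_5)|$. The squared $\ell^2$ norm of this
function is $\lesssim N\|Mq_4\|_{\ell^2}^2\lesssim1$. By Lemma \ref{lem:resonance} (iii), applied to $(k_4,k_5)$, the set
$|\Omega-E|\le N^{7/4}$ contributes
\[
\lesssim N^{7/8}\|Mq_4\|_{\ell^2}^2+N^{7/4}\|M^{1/2}q_4\|_{\ell^2}^2\lesssim N^{-1/8}.
\]
So $q_4^{\rm s}$ is fast. Finally, $q_4^{\rm m}$ is majorized by permutations of $C|k_1|\sum_l|q_4(l,k_1-l,k_2,k_3)|$. Each of the
numbers defining $\nu$, except $|k_2|+|k_3|$, is at least $|l-l_0|$ for some $l_0$ independent of $l$. Where $\nu$ is one of these,
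we use $|k_1|\le2M$. Where $\nu=|k_2|+|k_3|$, we use $|k_1|\le|m|+\nu\le2\nu$ and $M\ge|l|$. In both cases the sum over $l$ is
logarithmic. So $|q_4^{\rm m}|\lesssim N^{-1}$, and this form is fast.

\medskip
(7) {\em Degree four.} We have shown that, up to a negligible matrix, $-iT_e$ equals $\Op(\widetilde r_4+\Delta q_4)$, where
\[
\widetilde r_4:=r_3^\uparrow+r_*-A_2q_3^{\rm s}+A_4\Lambda_4 .
\]
This symbol is odd, and
\begin{equation}\label{eq:r4reg}
|\widetilde r_4|\lesssim\frac1N\quad\text{everywhere},\qquad|\nabla\widetilde r_4|\lesssim\frac1{N\mu}\quad\text{where }s<\mu/2 .
\end{equation}
For $r_*$ and $\Lambda_4$ this is clear. For $r_3^\uparrow$ it follows from \eqref{eq:orders}, because in that region $c_3^\pm$ is
evaluated at indices whose sum has modulus at least $\mu/2$. For $q_3^{\rm s}$ we have to differentiate
$(k_3+k_4)\,q_3(k_1,k_2,k_3+k_4)$. The largest modulus of the three arguments of $q_3$ is at least $\max(\mu,|k_3+k_4|)$. The
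smallest is at least $\min(\mu,|k_3+k_4|)$. So the bounds follow from \eqref{eq:Q} and \eqref{eq:gradq}.

To the pairing $\{1,2\},\{3,4\}$ we attach the number $|k_1+k_2|+|k_3+k_4|$, and similarly to the other two pairings. Let
$P_1\le P_2\le P_3$ be these three numbers. By \eqref{eq:odd}, $\widetilde r_4$ vanishes where $s=P_1=0$. Integrating
\eqref{eq:r4reg} along segments we obtain
\begin{equation}\label{eq:r4van}
|\widetilde r_4|\lesssim\frac1N\min\Big(1,\frac{P_1+s}\mu\Big),\qquad
|\widetilde r_4-\widetilde r_4^{\,0}|\lesssim\frac1N\min\Big(1,\frac s\mu\Big),
\end{equation}
where the minima are read as $1$ if $\mu=0$. For $k\in\Z^4$ define the even symbol
\[
q_4:=-\mathbf 1_{\mathcal G}\,\frac{\widetilde r_4^{\,0}}\Delta,\qquad\mathcal G:=\{M|m|<\e_0P_1P_2\}.
\]
We will use the elementary inequalities
\begin{equation}\label{eq:elem}
|m|\le P_1\le2\nu+|m|,\qquad\nu\le2\mu+P_1,\qquad\nu\le2P_2\le8M,\qquad M\le\mu+2P_2 .
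\end{equation}
The last one holds because the pairs of two different pairings form a cycle of length four. It shows that either $P_2\ge M/4$ or
$\mu\ge M/2$.

On $\mathcal G$ we have $P_1\ge1$ and $|m|\le4\e_0P_1$. Since $\e_0\le1/12$, this gives $|m|\le\nu$. Lemma \ref{lem:resonance} (ii)
and \eqref{eq:r4van} give $|q_4|\lesssim(NP_2\max(P_1,\mu))^{-1}$. In both cases of the alternative above, \eqref{eq:elem} shows
that $P_2\max(P_1,\mu)\ge\la M\ra\la\nu\ra/C$. So $q_4$ satisfies \eqref{eq:Q}.

Let $r_4:=\widetilde r_4+\Delta q_4=\widetilde r_4-\mathbf 1_{\mathcal G}\widetilde r_4^{\,0}$. Outside $\mathcal G$ we have
$\e_0P_1P_2\le Ms$. By the same alternative, either $P_1\le Cs$ or $P_1/\mu\le Cs/\la P_2\ra$ there. Using the first bound of
\eqref{eq:r4van} outside $\mathcal G$ and the second on $\mathcal G$, we find
\[
|c_4^\pm|+|r_4^\flat|\le\frac{C|r_4|}{\la s\ra}\lesssim\frac1{N(\la s\ra+\mu)}+\frac1{N(\la s\ra+P_2)}.
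\]
We reduce $r_4$. The first term on the right satisfies Lemma \ref{lem:fast}, with $W=\la k_3\ra^{-1}$ up to permutation. Its
$\ell^2$ norm is $\lesssim\la s\ra^{-1/2}$. The second term has $\ell^2$ norm $\lesssim N^{-1/2}$, since $P_2\ge\nu/2$. Hence
$\Op(r_4^\flat)$ and $c_4\star\Psi$ are fast. By H\"older's inequality, $c_4\star q$ has size
\[
\lesssim\sup_s\sum_{|\ell|\le CN}\big(\la s+\ell\ra^{-1/2}+N^{-1/2}\big)N^{-1}\lesssim N^{-1/2}.
\]
Next, $|r_4^\downarrow|\lesssim\sum_{|l|\le N}N^{-1}\la s+l\ra^{-1}\lesssim N^{-1}$, so $\Op(r_4^\downarrow)$ is fast. Finally,
$r_4^\uparrow$ is majorized by permutations of $N^{-1}W$, where
\[
W=\frac1{\la s\pm k_5\ra+|k_4|}\qquad\text{or}\qquad W=\frac1{\la k_3+k_4\ra+\la k_3+k_5\ra}.
\]
Both functions satisfy the hypothesis of Lemma \ref{lem:fast}. All the terms have now been treated.
\end{proof}

\section{The convergence of the flows}\label{sec:conv}
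In this section we prove the results stated in the Introduction. Let $v(t)$ and $e(t)$ be the polynomials of Proposition
\ref{prop:normal} evaluated at $u=u_N(t)$. They satisfy \eqref{eq:defect}. Fix $n\ge1$ and $0<\e<1/2$. For an integer
$K\in[N,2N]$ put $\kappa:=K^\e$. {\em The estimates of this section hold with overwhelming probability, uniformly in $K$,
$|t|\le\kappa$ and $z\in\Gamma^n$.}

We apply Lemma \ref{lem:Gauss} (ii) to $D_\kappa^{-1/2}T_wD_\kappa^{-1/2}$, using
$\sum_{b:\,|b-a|\le2N}(a+\kappa)^{-1}(b+\kappa)^{-1}\lesssim\kappa^{-1}$. We apply Lemma \ref{lem:Gauss} (i) to $T_q$ and to $\Pi v$.
This gives
\begin{equation}\label{eq:adm}
\|\Pi v(t)\|_{-1/2}\lesssim1,\qquad\big\|D_\kappa^{-1/2}T_{v(t)}D_\kappa^{-1/2}\big\|\lesssim\kappa^{-1/2}.
\end{equation}
The same bounds hold for $\xi^K$. In particular, these potentials are admissible for large $N$.

\begin{Lem}\label{lem:dynamic}
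$\big|e^{-in\gamma t}\,\Phi(i/\kappa,v(t))-\Phi(t+i/\kappa,v(0))\big|\lesssim\kappa^{C_n}N^{-1/16}$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:dynamic}]
We first estimate the operator $\mathcal K$ of Lemma \ref{lem:vectors}. The part coming from $q$ and from $(\LL-\LL_0)w$ has size
$\lesssim N^{3/2}$, by \eqref{eq:Qnorms} and Lemma \ref{lem:generator}. The rest has entries
$i(\omega(m)+\widetilde\omega(a)-\widetilde\omega(b))\sigma(m)u_m$, where $m=b-a$ and $|m|\le N$. Since $\widetilde\omega$ has
Lipschitz constant $CN$, the first factor is at most $CN\min(a,b,N)$. After division by $(\la a\ra\la b\ra)^{1/2}$, the rows and
columns of coefficients have $\ell^2$ norm $O(N^{3/2})$. Lemma \ref{lem:Gauss} and \eqref{eq:Df} now give
\begin{equation}\label{eq:slow}
\|\DD f\|_{1/2}+\|\DD f'\|_{1/2}\lesssim Z^{C_n}N^{3/2}.
\end{equation}

We claim that
\begin{equation}\label{eq:average}
\Big|\int_0^t\la\A f|f'\ra\,dt'\Big|\lesssim Z^{C_n}N^{-1/16}
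\end{equation}
if $\A$ is small or fast. For a small form this follows from Lemma \ref{lem:Gauss} (i), since $|t|\le Z$. Let $\A=\Op(r)$ be fast,
and put $\Theta:=\Omega+\widetilde\omega(a)-\widetilde\omega(b)$. The part of $\A$ where $|\Theta|\le N^{7/4}$ has size
$\lesssim N^{-1/16}$, so it satisfies \eqref{eq:average} for the same reason. Call $\A'$ the other part, and let $\Y$ be obtained by
dividing its symbol by $i\Theta$. Then
\[
\la\A'f|f'\ra=\frac d{dt}\la\Y f|f'\ra-\big\la\big((\LL-\LL_0)\Y\big)f\,\big|\,f'\big\ra-\la\Y\DD f|f'\ra-\la\Y f|\DD f'\ra .
\]
The size of $\Y$ is $\lesssim N^{-7/4}$. By Lemma \ref{lem:generator}, that of $(\LL-\LL_0)\Y$ is $\lesssim N^{-1/4}$. Together with
\eqref{eq:slow} this proves \eqref{eq:average}. The exceptional event does not depend on $z$, because the scalar forms do not.

By Proposition \ref{prop:normal}, \eqref{eq:average} holds for $\A=T_e$. Now integrate \eqref{eq:Duhamel} from $0$ to $t$ with
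$\tau=t+i/\kappa$, and use \eqref{eq:contour} and Lemma \ref{lem:vectors}. The resulting time integral is that of $\la T_ef|f'\ra$
against the weight $e^{-in\gamma t'}\prod_je^{i(\tau-t')(2z_j+1)}$. This weight and its derivative in $t'$ are
$\lesssim Z\prod_je^{-2\re z_j/\kappa}$. We integrate by parts in $t'$, apply \eqref{eq:average}, and then integrate over $\Gamma^n$.
\end{proof}

The next lemma recovers the Fourier coefficient of the model from the complex time $i/\kappa$.

\begin{Lem}\label{lem:recover}
$\big|\Phi(i/\kappa,v(t))-\widehat{u_N}(t,n)\big|\lesssim\kappa^{-1/2}$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:recover}]
Let $X$ be the space $H_+^{-1/2}$ with the norm $\|D_\kappa^{-1/2}\cdot\|_0$. Then $\|S^*\|_{X\to X}\le2$, $\|\Pi v\|_X\lesssim1$, and
$|\la g|1\ra|\le\kappa^{1/2}\|g\|_X$. On the rays $z\in-\kappa+e^{\pm i\pi/4}[0,\infty)$ we have
$\|D_\kappa(D-z)^{-1}\|\le\sqrt2$. By \eqref{eq:adm}, the Neumann series $R(z)=\sum_j(D-z)^{-1}(T_v(D-z)^{-1})^j$ converges there in
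the operator norm of $X$. Its first term is $O(1/\kappa)$ and its ratio is $\lesssim\kappa^{-1/2}$. Cauchy's formula on these rays gives
\[
e^{-(2L_v+1)/\kappa}=E_0+E_1+E_2,\qquad\|E_j\|_{X\to X}\lesssim\kappa^{-j/2}.
\]
Here $E_0=e^{-(2D+1)/\kappa}$, and $(E_1)_{ba}$ is $-\widehat v(b-a)$ times the divided difference of $y\mapsto e^{-(2y+1)/\kappa}$ at
$a,b$.

Insert this expansion into \eqref{eq:Phi}. The terms containing $E_2$, or at least two factors $E_1$, are
$\lesssim\kappa^{1/2}\kappa^{-1}$. The term containing only $E_0$ equals $e^{-n^2/\kappa}\widehat v(n)$, and it differs from
$\widehat{u_N}(t,n)$ by $\lesssim\kappa^{-1}$. The remaining terms add up to
\[
\sum_lJ(l)\,\widehat v(l)\,\widehat v(n-l),\qquad|J(l)|\le C\min(\kappa^{-1},\la l\ra^{-1}),
\]
with $J$ deterministic. As $n\ne0$, the part quadratic in $w$ belongs to the second Wiener chaos. Its $L^2(\PP)$ norm is at most
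$C(\sum|J(l)|^2)^{1/2}\le C\kappa^{-1/2}$. The part involving $q$ has norm $\lesssim N^{-1}$ by \eqref{eq:Qnorms}. We conclude by
Lemma \ref{lem:Gauss} (i).
\end{proof}

It remains to remove the dependence on the model from the initial potential. For $0\le\vartheta\le1$ let
\[
\sigma_\vartheta:=(1-\vartheta)\sigma+\vartheta\mathbf 1_{[-K,K]},\qquad
\lambda_\vartheta:=1+\sum_{l\ge1}\frac{\sigma_\vartheta(l)^2}l .
\]
Then $\lambda_1=H_K$, and $|2\lambda_0-\gamma-V_N|\lesssim N^{-1}$ by \eqref{eq:gamma}.

\begin{Lem}\label{lem:static}
$\big|\Phi(t+i/\kappa,v(0)-\lambda_0)-\Phi(t+i/\kappa,\xi^K-H_K)\big|\lesssim\kappa^{C_n}N^{-1/2}$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:static}]
The two potentials are joined by the admissible curve $v_\vartheta:=\sigma_\vartheta(D)\xi+(1-\vartheta)q-\lambda_\vartheta$. We have
$\partial_\vartheta v_\vartheta=r(D)\xi-q-\partial_\vartheta\lambda_\vartheta$, where $r:=\mathbf 1_{[-K,K]}-\sigma$ satisfies
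$|r(m)|\le C|m|/N$. The form $T_q$ is small. We reduce $r$, using $v_\vartheta$ in place of $v$. Since
$|c^\pm|+|r^\flat|\le C/N$, all the resulting terms are small except for the diagonal form with symbol
\[
r^\downarrow(a,a)=2\sum_{l\in\Z}\sigma_\vartheta(l)\,r(l)\,\frac{\theta(a+l,a)}{a+l}.
\]
We compare it with $\partial_\vartheta\lambda_\vartheta=2\sum_{l\ge1}\sigma_\vartheta(l)r(l)/l$. Every term of either sum is
$O(N^{-1})$, and $|l|\le2N$. For $|l|>4\la a\ra$ the corresponding terms differ by $O(a/(N|l|))$. Hence
$|r^\downarrow-\partial_\vartheta\lambda_\vartheta|\lesssim\bs/N$, and this difference is small too.

All these forms are polynomials in $\vartheta$ of bounded degree, so Lemma \ref{lem:Gauss} (i) applies to them uniformly in
$\vartheta$. By Lemma \ref{lem:vectors}, $|\partial_\vartheta G(z,v_\vartheta)|\lesssim Z^{C_n}N^{-1/2}$. The lemma follows from
\eqref{eq:contour}.
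\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The mean is conserved and the fields are real, so it suffices to consider $n\ge1$. Put
\[
X_N(t):=e^{inV_Nt}\,\widehat{u_N}(t,n),\qquad Y_K(\tau):=\Phi(\tau,\xi^K-H_K).
\]
Thus $X_N$ is the $n$-th Fourier coefficient of $\widetilde u_N$, while $Y_K$ does not depend on the model. By \eqref{eq:sym},
\[
\Phi(t+i/\kappa,v(0)-\lambda_0)=e^{2in\lambda_0t}e^{-2n\lambda_0/\kappa}\,\Phi(t+i/\kappa,v(0)).
\]
We also have $\lambda_0\lesssim1$ and $|X_N(t)|\lesssim1$. The three lemmas above therefore give
\begin{equation}\label{eq:final}
|X_N(t)-Y_K(t+iK^{-\e})|\lesssim\kappa^{-1/2}+\kappa^{C_n}N^{-1/16},\qquad N\le K\le2N,\quad|t|\le K^\e .
\end{equation}
Choose $\e$, depending only on $n$, such that $(C_n+1)\e\le1/16$. For large $N$ the left side of \eqref{eq:final} is then at most
$N^{-\e/3}$. Using this for the pairs $(N,K)$ and $(K,K)$ we obtain, with overwhelming probability,
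\[
\sup_{N\le K\le2N}\ \sup_{|t|\le N^\e}|X_N(t)-X_K(t)|\le2N^{-\e/3}.
\]
We sum these bounds, and the probabilities of the exceptional events, over $N,2N,4N,\dots$. It follows that $X_N$ converges almost
surely, locally uniformly, to a continuous function $X_\infty$. It also follows that
$\sup_{|t|\le N^\e}|X_N-X_\infty|\le CN^{-\e/3}$ with overwhelming probability. By \eqref{eq:final} with $K=N$ and the
Borel--Cantelli lemma,
\begin{equation}\label{eq:limit}
X_\infty(t)=\lim_{N\to\infty}Y_N(t+iN^{-\e})
\end{equation}
almost surely, locally uniformly in $t$. Hence $X_\infty$ is independent of the model. We define $\widehat{u_\infty}(t,n):=X_\infty(t)$.
This proves (i) with $\e_n=\e/4$.

For every $t$, $\widetilde u_N(t)$ is a white noise, and hence so is its limit $u_\infty(t)$. In particular, the fourth moments of
all their Fourier coefficients are uniformly bounded. So (i) implies $\sup_{|t|\le T}\E|X_N(t)-X_\infty(t)|^2\to0$. Item (ii)
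follows by dominated convergence in the sum over $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BO}]
Again we may assume $n\ge1$. For real $t$, $Y_N(t)$ is the $n$-th Fourier coefficient of $(\mathcal S^t\xi^N)(x+2H_Nt)$, by
\eqref{eq:sym}. The proof of \eqref{eq:adm} also applies with $\kappa$ replaced by $\kappa_0:=(\log N)^{C'}$, with implicit constants
independent of $C'$. If $C'$ is large, the Lax operator $L$ of $\xi^N-H_N$ therefore satisfies
$\frac12D_{\kappa_0}\le L+\kappa_0\le\frac32D_{\kappa_0}$ with overwhelming probability. Then $e^{i\tau(2L+1)}$ is uniformly bounded for
the norm $\|D_{\kappa_0}^{-1/2}\cdot\|_0$ in the strip $0\le\im\tau\le1/\kappa_0$. By \eqref{eq:Phi}, $|Y_N(\tau)|\lesssim1$ in this
strip. For $\varphi\in C_c^\infty(\R)$, holomorphy gives
\[
\Big|\int\varphi(t)\big(Y_N(t+iN^{-\e})-Y_N(t)\big)dt\Big|
=\Big|\int_0^{N^{-\e}}\!\!\int\varphi'(t)\,Y_N(t+iy)\,dt\,dy\Big|\lesssim N^{-\e}\|\varphi'\|_{L^1}.
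\]
The proposition follows from \eqref{eq:limit} and the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:flow}]
We have seen that $u_\infty(t)$ is a white noise. The maps $\mathcal W_N^t:\xi\mapsto\widetilde u_N(t)$ form a group of measure
preserving transformations, because \eqref{eq:model} commutes with translations. By Theorem \ref{th:main},
$g\circ\mathcal W_N^t\to g\circ\mathcal W^t$ in $L^2(\PP)$ if $g$ is a bounded Lipschitz function of finitely many Fourier
coefficients. Such functions are dense, and the composition operators are isometries. So these operators converge strongly, and the
group law passes to the limit.
\end{proof}

\appendix
\section{Auxiliary results}
This appendix contains the three technical lemmas used above. The first one transfers Gaussian bounds to all times by invariance,
following an idea of Bourgain \cite{Bou}.

\begin{Lem}\label{lem:Gauss}
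Let $N^{-2}\le Y\le N^2$. The following bounds hold for $u=u_N(t)$, with overwhelming probability, simultaneously for all $|t|\le N$.
\begin{itemize}
\item[(i)] If $Q$ is a polynomial of bounded degree in $(u_l)_{|l|\le2N}$ with values in a Hilbert space, and $\E\|Q\|^2\le Y^2$,
then $\|Q\|\lesssim Y$.
\item[(ii)] Let $y(a,b)$ be deterministic and zero for $|b-a|>2N$, with $|y(a,b)|\le CN^2(\la a\ra\la b\ra)^{-1/2}$. If its rows and
columns have $\ell^2$ norm at most $Y$, then the matrix $(y(a,b)u_{b-a})_{a,b\ge0}$ has operator norm $\lesssim Y$.
\end{itemize}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:Gauss}]
First fix $t$, so that $u$ is a white noise. Then (i) follows from hypercontractivity and Markov's inequality. In (ii), the entries
with $\max(a,b)>N^{10}$ contribute at most $CN^{-8}\sum_{|l|\le2N}|u_l|$ to the norm. For the remaining finite matrix we use
\cite[Theorem 1.5]{Tropp}: if $g_j$ are independent standard real Gaussians and $B_j$ are $d\times d$ matrices with
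$\|\sum B_j^*B_j\|\le Y^2$ and $\|\sum B_jB_j^*\|\le Y^2$, then $\PP(\|\sum g_jB_j\|\ge RY)\le2d\,e^{-R^2/2}$. In our case these two sums
are diagonal, and their entries are the squared norms of the rows and columns of $y$. We take $R=\log N$.

The Euclidean norm of $(u_l)_{|l|\le2N}$ is conserved, and it is at most $N$ with overwhelming probability. On this event, the
quantities in (i) and (ii) are Lipschitz in $t$ with constant $N^C$. It therefore suffices to take a union bound over a grid of
$N^{C'}$ times.
\end{proof}

The next lemma describes the generator on Wiener chaos. Compare \cite{GP} for the Burgers nonlinearity.

\begin{Lem}\label{lem:generator}
Let $Q=\sum_{k\in\Z^j,\ m=\mathrm{const}}r(k)\wick{u_k}$, with $r$ symmetric. Then
\[
\|\LL_1Q\|_{L^2(\PP)}\le C\|Mr\|_{\ell^2},\qquad\|\LL_dQ\|_{L^2(\PP)}\le CN^{(3-d)/2}\|Mr\|_{\ell^2}\quad(d\ge2).
\]
Moreover, $\LL_2Q$ is $-iA_2$ times the sum of the Wick polynomials with the ``split'' and ``merged'' symbols
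\begin{align*}
r^{\rm s}&=j\,\Sym\ (k_j+k_{j+1})\,\rho(k_j+k_{j+1})\rho(k_j)\rho(k_{j+1})\,r(k_1,\dots,k_{j-1},k_j+k_{j+1}),\\
r^{\rm m}&=j(j-1)\,\Sym\ k_1\rho(k_1)\sum_l\rho(l)\rho(k_1-l)\,r(l,k_1-l,k_2,\dots,k_{j-1}).
\end{align*}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:generator}]
The operator $\LL_1$ multiplies the symbol by $-iA_1\sum k_i\rho(k_i)^2$. For $d\ge2$,
\begin{equation}\label{eq:Ld}
\LL_dQ=-ijA_dN^{2-d}\sum_k\ \sum_{l_1+\dots+l_d=k_j}k_j\,\rho(k_j)\rho(l_1)\cdots\rho(l_d)\,r(k)
\wick{u_{k_1}\cdots u_{k_{j-1}}}\wick{u_{l_1}\cdots u_{l_d}}.
\end{equation}
Consider the term of Wick's formula with $h$ contractions, say $l_i=-k_i$ for $i\le h$. If $h=d$, then $k_1+\dots+k_d+k_j=0$. Apart
from the factor $k_j$, the summand is symmetric in these $d+1$ variables, so this term vanishes. If $h<d$, we apply the
Cauchy--Schwarz inequality to the sum over $k_1,\dots,k_h$, which costs $CN^h$ in the squared norm. For given $k$ there are
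$O(N^{d-h-1})$ choices of $l_{h+1},\dots,l_d$. The squared norm is thus at most $CN^{4-2d}N^{d-1}\|Mr\|_{\ell^2}^2$.

For $d=2$, the term with $h=0$ gives $r^{\rm s}$. In the term with $h=1$ we may replace the factor $k_j$ by $(k_1+k_j)/2$, by
symmetry. After relabelling this gives $r^{\rm m}$.
\end{proof}

The last lemma is where the convexity of the dispersion relation is used. The numbers $P_1,P_2$ were defined in Step (7) of
Section \ref{sec:normal}.

\begin{Lem}\label{lem:resonance}
There are constants $0<\e_0\le1/12$ and $C>0$, independent of $N$, such that the following holds for $M\le2N$.
\begin{itemize}
\item[(i)] If $j=3$ and $|m|\le\e_0\mu$, then $|\Delta|\ge M\mu/C$.
\item[(ii)] If $j=4$ and $M|m|<\e_0P_1P_2$, then $|\Delta|\ge P_1P_2/C$.
\item[(iii)] For $\ell\in\Z$ and $E\in\R$, at most $C(N^{7/8}+N^{7/4}/\la\ell\ra)$ integer pairs with $k_1+k_2=\ell$ satisfy
$|\omega(k_1)+\omega(k_2)-E|\le N^{7/4}$.
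\end{itemize}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{lem:resonance}]
On $[0,10N]$ we have $1/C\le\omega''\le C$, and $\omega(0)=\omega'(0)=0$. Hence
\begin{equation}\label{eq:second}
|\omega(x+y+y')-\omega(x+y)-\omega(x+y')+\omega(x)|\ge|yy'|/C
\end{equation}
whenever the four arguments lie in this interval. In particular, $\omega$ is superadditive there.

Suppose first that $m=0$. Then (i) is \eqref{eq:second} with $x=0$. In (ii) there are two cases, up to permutations and a global
sign. If $k_1,k_2\ge0\ge k_3,k_4$, then \eqref{eq:second} gives $|\Omega|\ge|k_1+k_3||k_1+k_4|/C$. If
$k_1\ge k_2\ge k_3\ge0\ge k_4$, then superadditivity and \eqref{eq:second} give
$|\Omega|\ge k_1k_2/C\ge(k_1+k_3)(k_2+k_3)/(4C)$. In both cases the product on the right is at least $P_1P_2/4$.

For general $m$, subtract $m$ from one of the $k_i$. This changes $\Delta$ by $O(M|m|)$. It changes $M$, $\mu$, $P_1$ and $P_2$ by at
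most $|m|$. In (ii) we have $|m|\le4\e_0P_1$. Items (i) and (ii) follow if $\e_0$ is small enough.

Item (iii) is trivial for $\ell=0$, and by oddness we may assume $\ell>0$. The function $x\mapsto\omega(x)+\omega(\ell-x)$ has second
derivative at least $1/C$ on $[0,\ell]$. This interval therefore contributes $O(N^{7/8})$ points. On each side of the interval the
function is monotone, with derivative of modulus at least $\ell/C$. The two sides contribute $O(1+N^{7/4}/\ell)$ points.
\end{proof}

\end{document}
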